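\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

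\begin{document}

\title[Hyperquotient flips]{On the termination of hyperquotient flips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over the algebraic closure of a finite field, a sequence of flips between
strongly $F$-regular pairs with hyperquotient singularities is finite. This
holds in every dimension and every positive characteristic, and resolution of
singularities is not assumed. We prove Ambro's lower semi-continuity of
minimal log discrepancies for such pairs, and we replace the ascending chain
condition in Shokurov's argument by a bound on volumes over a local field.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Minimal log discrepancies (m.l.d.'s) were introduced with a view to the
termination of flips. Shokurov \cite{Sh04} proved that termination follows,
in characteristic zero, from the next two statements.

\begin{conj}\label{lsc} \cite{Am}
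For a log variety $(X,B)$, the function $x\mapsto a(x;B)$ is lower
semi-continuous on the closed points of $X$.
\end{conj}

\begin{conj}\label{acc} \cite{Sh88}
If the dimension is fixed and the coefficients lie in a set satisfying the
descending chain condition, then m.l.d.'s satisfy the ascending chain
condition.
\end{conj}

In characteristic zero, Conjecture~\ref{lsc} was proved for threefolds and
toric varieties by Ambro \cite{Am}, for local complete intersections in
\cite{EMY,EM04}, and for quotient and hyperquotient singularities in
\cite{Na,NS22,NS26}. Proofs of the general case have been given by Landi
\cite{La} and announced by Liu (see \cite{GNS}). Conjecture~\ref{acc} is open,
and so is termination. Recent cases of the latter are fourfolds \cite{OA},
sequences starting from a Gorenstein terminal variety of dimension at most
six \cite{Six}, and klt pairs with big boundary \cite{Ha}.

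In positive characteristic much less is available. We show that over $\Fb$ one
can nevertheless prove termination, without Conjecture~\ref{acc}, for the
class of singularities modelled on the terminal points of threefolds.

\begin{defn}\label{hq}
Let $X$ be $\Q$-factorial, and let $N$ be a positive integer such that $NB$ is
integral. We call $(X,B)$ an {\em $N$-hyperquotient} if for every closed point
$x$ there is a finitely generated group $\Lambda$ of Weil divisors, containing
$K_X$ and $NB$, such that
$$
\Spec_X\bigoplus_{D\in\Lambda}\cO_X(D)
$$
is a local complete intersection over a neighborhood of $x$.
\end{defn}

Thus $X$ is locally the quotient of a complete intersection by a finite
diagonalizable group scheme (see Section 4). The order of this group is not
bounded, and it may be divisible by $p$. For $B=0$, the class contains the
simplicial toric varieties, and the $\Q$-factorial varieties whose index one
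covers are complete intersections.

\begin{mthm} We work over $\Fb$.
\begin{enumerate}
\item Conjecture~\ref{lsc} holds for strongly $F$-regular $N$-hyperquotients.
In particular, $a(x;B)\le\dim X$ at every closed point of such a pair.
\item Fix $N$. Every sequence of flips
$$(X_0,B_0)\dashrightarrow (X_1,B_1)\dashrightarrow\cdots$$
of projective, strongly $F$-regular $N$-hyperquotients is finite.
\end{enumerate}
\end{mthm}

The idea of part (2) is the following. For a finite field $k$, the log
canonical divisor defines a measure on the $k((t))$-points of $X_i$, and flips
decrease it. A $k$-point of index $r$ carries a mass comparable to $r$ or
larger. So the indices at $k$-points stay bounded, and only finitely many
flipping loci contain a $k$-point. Lower semi-continuity then deals with the
points whose fields of definition grow.

This measure goes back to Weil. It was brought into birational geometry by
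Batyrev \cite{Ba} and Wang \cite{Wa}, who used its monotonicity, and it was
studied on singular varieties by Yasuda \cite{Ya}. Stringy invariants are used
as monotone quantities in \cite{Ta,CY}. Our use of group elements close to the
identity comes from the toric case of Conjecture~\ref{acc} \cite{Bo}. The
proof of part (1) follows the pattern of \cite{EM04,Na,NS22}, with Frobenius
splittings in place of the arguments special to characteristic zero. The last
step of part (2) is the one of \cite{Sh04}.

We do not prove Conjecture~\ref{acc}, and we obtain nothing in characteristic
zero: an infinite sequence of complex flips need not have a prime of good
reduction. The assumptions on singularities are made on every $X_i$. We do not
claim that flips preserve them.

Section 1 recalls arcs and measures. Section 2 establishes the finiteness
properties of m.l.d.'s that are usually read off a resolution. Part (1) is
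proved in Section 3. Section 4 contains the lower bound for the mass of a
point, and part (2) is proved in Section 5.

\section{Prerequisites}

Varieties are defined over $\Fb$. A {\em pair} $(X,B)$ is a normal
$\Q$-factorial variety $X$ of dimension $n\ge1$, with an effective
$\Q$-divisor $B$. We write $a(E;B)$ for the log discrepancy of a prime divisor
$E$ on a normal birational model of $X$. For a nonempty closed subset
$Z\subsetneq X$ we set
$$
a(Z;B)=\inf\{a(E;B);\ c_X(E)\subseteq Z\}.
$$
We fix $r>0$ such that $rK_X$ and $rB$ are Cartier. All log discrepancies lie
in $\frac1r\Z$.

\begin{defn}
The pair $(X,B)$ is {\em strongly $F$-regular} if, on every affine open set
and for every effective divisor $D$ on it, there is $P=p^\nu>1$ such that
$$\cO_X\to F^\nu_*\cO_X(\lceil (P-1)B\rceil+D)$$
splits.
\end{defn}

Such a splitting makes $(X,B+\frac1{P-1}D)$ log canonical \cite{HW}.
Hence for every nonzero ideal sheaf $\mathfrak a$ there is a constant $C$ with
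\begin{equation}\label{unif}
\ord_E\mathfrak a\le C\, a(E;B)\quad\text{for all }E.
\end{equation}

\begin{notation}
Let $\ff$ be the Jacobian ideal of $X$. Let $\fj$ be the ideal such that
$(\wedge^n\Omega_X)^{\otimes r}\to\cO_X(r(K_X+B))$ has image
$\fj\cdot\cO_X(r(K_X+B))$. Denote by $C_{b,j}$ the set of arcs with
$\ord\ff=b$ and $\ord\fj=j$, and by $C_{b,j}(Z)$ the subset of arcs centered
in $Z$. For a cylinder $C\subseteq C_{b,j}$, let $C^m$ be its image in the
scheme of $m$-jets. The {\em codimension} and the {\em weight} of $C$ are
$$
\codim C=(m+1)n-\dim C^m\quad(m\gg0),\qquad w(C)=\codim C-j/r .
$$
\end{notation}

For $m\ge b$, an $m$-jet along which $\ff$ has order $b$ lifts to an arc as
soon as it lifts to an $(m+b)$-jet. Its liftable $(m+1)$-jets then form an
affine space of dimension $n$ \cite{DL}, \cite[\S4]{EM09}. So $C^m$ is
constructible, the codimension is well defined, and $C$ has finitely many
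components of minimal codimension.

The following dictionary is due to \cite{ELM,dFEI,EM09} in characteristic
zero, and to \cite{Zhu,IR} in general.

\begin{thm}\label{dict}
\begin{itemize}
\item[i)] Let $E$ be a prime divisor over $X$. The arcs transversal to $E$ at
a point of a sufficiently small dense open subset of $E$ map onto a cylinder
$C_E$ contained in some $C_{b,j}$. Its generic arc defines $\ord_E$, and
$w(C_E)=a(E;B)$.
\item[ii)] Let $C\subseteq C_{b,j}$ be a cylinder whose centers are not dense
in $X$. The generic arc of a component of $C$ of minimal codimension defines a
valuation $s\ord_E$, where $s$ is a positive integer, and
$s\,a(E;B)\le w(C)$.
\end{itemize}
\end{thm}

Suppose that $(X,B)$ is defined over a finite field $k$ with $q$ elements.
Put $\cO=k[[t]]$, $K=k((t))$ and $|t|=q^{-1}$.

\begin{defn}
The measure $\mu_{X,B}$ on $X(\cO)$ is given by $|\omega|^{1/r}$ on the arcs
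centered in an open set where $\omega$ generates $\cO_X(r(K_X+B))$. The arcs
contained in a proper closed subset have measure zero. For $x\in X(k)$ we write
$\mu_{X,B}(x)$ for the measure of the arcs centered at $x$.
\end{defn}

For a cylinder $C\subseteq C_{b,j}$ defined over $k$ by conditions on
$m$-jets, with $m\ge2b$, Hensel's lemma gives (cf. \cite{Ya})
\begin{equation}\label{count}
\mu_{X,B}(C)=q^{\,j/r-(m+1)n}\,\#C^m(k).
\end{equation}
By the Lang--Weil estimates, as $k$ grows,
\begin{equation}\label{LW}
\limsup\ \log_q\mu_{X,B}(C)=-w(C).
\end{equation}

Finally, let $X\to Z\leftarrow X^+$ be a $(K_X+B)$-flip. Let $L\subset X$ be
the flipping locus, and let $L^+\subset X^+$ be the inverse image of its image
in $Z$. Then $X\setminus L\cong X^+\setminus L^+$. On a common normal model,
the pull-back of $K_X+B$ minus the pull-back of $K_{X^+}+B^+$ is effective,
and its support is the whole inverse image of $L$ \cite[3.38, 3.39]{KM}. So
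$a(E;B)\le a(E;B^+)$, with strict inequality if and only if
$c_X(E)\subseteq L$.

\section{The mld stratification without resolution}

The first part of the next statement is a version of \cite[\S2]{Am}.

\begin{thm}\label{finite} (Finiteness) Let $(X,B)$ be strongly $F$-regular.
\begin{itemize}
\item[i)] For every real number $s$, the set $\{x;\ a(x;B)\le s\}$ is
constructible. If it contains a dense subset of an irreducible closed set
$Z\subsetneq X$, then some divisor $E$ with center $Z$ has
$a(E;B)\le s-\dim Z$.
\item[ii)] For a closed set $Z\subsetneq X$, only finitely many divisors with
center in $Z$ have $a(E;B)<a(Z;B)+1$.
\item[iii)] If $q$ is large, $\mu_{X,B}$ has finite total mass. For a fixed
closed point $x$ we have $\mu_{X,B}(x)=O(q^{-a(x;B)})$ as $k$ grows.
\end{itemize}
\end{thm}

\begin{proof}
Apply (\ref{unif}) to $\ff\fj$. Together with Theorem~\ref{dict}, this gives a
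constant $C_0$ such that every nonempty cylinder $C\subseteq C_{b,j}$
satisfies
\begin{equation}\label{level}
b+j\le C_0\,w(C).
\end{equation}
Theorem~\ref{dict} also gives $a(Z;B)=\min_{b,j}w(C_{b,j}(Z))$.

$i):$ By (\ref{level}), only finitely many $(b,j)$ can give a weight at most
$s$. For each of them, $w(C_{b,j}(x))$ is determined by the dimension of the
fiber of $C^m_{b,j}\to X$ over $x$, for a fixed $m$. This proves
constructibility. If $w(C_{b,j}(x))\le s$ on a dense subset of $Z$, there is a
cylinder of weight at most $s-\dim Z$ whose generic arc is centered at the
generic point of $Z$. Now apply Theorem~\ref{dict}$.ii)$.

$ii):$ The cylinder $C_E$ lies in $C_{b,j}(Z)$ for one of finitely many
$(b,j)$. The difference of their weights is an integer in $[0,1)$, so it is
zero. Hence $\ord_E$ is defined by one of the finitely many components of
$C_{b,j}(Z)$ of minimal codimension.

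$iii):$ We may assume $X$ is affine. Take $m=2b+j$. Each of $C_{b,j}^m$ and
$C_{b,j}(x)^m$ is a linear projection of an open subset of an algebraic set
defined by equations of bounded degree in $O(m+1)$ variables. By B\'ezout's
inequality, the degrees of the components of its closure add up to at most
$D^{m+1}$, for a constant $D$. An affine variety of dimension $\delta$ and
degree $d$ has at most $dq^\delta$ rational points. So (\ref{count}) gives
$$
\mu_{X,B}(C)\le D^{2b+j+1}q^{-w(C)}\quad\text{for }C=C_{b,j}\text{ or }
C_{b,j}(x).
$$
Sum over $(b,j)$ and use (\ref{level}). For the second claim, use also that
$w(C_{b,j}(x))\ge a(x;B)$.
\end{proof}

\section{Lower semi-continuity for hyperquotients}

\begin{prop}\label{precise}
Let $(X,B)$ be a strongly $F$-regular $N$-hyperquotient. Let $E$ be a prime
divisor over $X$, with center $Z$ of dimension $d$. Then
$$a(x;B)\le a(E;B)+d$$
for every closed point $x\in Z$.
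\end{prop}

\begin{proof} (of part (1) of the Main Theorem)
Taking for $E$ a prime divisor on $X$ through $x$, we get $a(x;B)\le n$.
Equality holds on a dense open set. For $s<n$, Theorem~\ref{finite}$.i)$ and
Proposition~\ref{precise} show that the constructible set
$\{x;\ a(x;B)\le s\}$ contains every component of its closure.
\end{proof}

We begin the proof of the proposition by writing down equations.

\begin{notation}\label{pres}
Fix $x$, and $\Lambda$ as in Definition~\ref{hq}. Let
$\Lambda_x\subseteq\Lambda$ consist of the divisors which are Cartier at $x$,
and let $G=\Lambda/\Lambda_x$, a finite group. Set
$$T=\Hom(\Lambda,\G_m),\qquad T_0=\Hom(\Lambda_x,\G_m),\qquad\rho=\dim T.$$
Shrink $X$ to an affine variety on which $\Lambda_x$ consists of principal
divisors, and put
$$
R=\bigoplus_{D\in\Lambda}H^0(X,\cO_X(D)),\qquad W=\Spec R .
$$
The map $W\to X$ is a good quotient by $T$, and a $T$-torsor over the
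nonsingular locus. Choose units $u^\lambda\in R_\lambda$, multiplicative in
$\lambda\in\Lambda_x$.

The ideal $\mathfrak M$ generated by $\fm_x$ and by the $R_D$ with
$D\notin\Lambda_x$ defines the closed orbit $O\cong T_0$ over $x$. Choose
homogeneous $x_1,\ldots,x_e\in\mathfrak M$, of degrees $D_1,\ldots,D_e$, which
together with the $u^\lambda$ generate $R$. They embed $W$ in
$$U=T_0\times\A^e.$$
By the graded Nakayama lemma, the ideal of $W$ is generated along $O$ by
homogeneous elements $f_1,\ldots,f_c$, where $c=e-n$. Disjoint closed
$T$-stable sets are separated by invariants. So after shrinking $X$ again,
$W=\{f_1=\cdots=f_c=0,\ \phi\ne0\}$ for some $\phi$ of degree zero.
\end{notation}

Enlarging $\Lambda$ without changing $G$ replaces $W$ by its base change under
a faithfully flat homomorphism of tori $T_0'\to T_0$. So the complete
intersection property depends only on the subgroup
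$G\subseteq\Cl(\cO_{X,x})$.

\begin{lem}\label{fedder}
Let $\Delta$ be a homogeneous function on $U$ which is not zero on $W$. There
is a power $P$ of $p$ such that $\Delta\,(f_1\cdots f_c)^{P-1}$ contains a
monomial $u^\lambda x^\alpha$ with all $\alpha_j<P$. For $\Delta=1$ we may
take $P=p$.
\end{lem}

\begin{proof}
Let $H$ be the divisor of zeros of $\Delta$ on $X$, and let
$\varphi:F^\nu_*\cO_X(H)\to\cO_X$ be a splitting. If $H=0$ we may take
$\nu=1$. Extended to the function field, $\varphi$ maps $\cO_X(PD+H)$ to
$\cO_X(D)$. Send a homogeneous $s\in R$ to $\varphi(s/\Delta)\in R_D$ if
$\deg s=\deg\Delta+PD$, and to zero if there is no such $D$. This is an
$R$-linear map $F^\nu_*R\to R$ taking $\Delta$ to $1$. By Fedder's lemma
\cite{Fe}, $\Delta(f_1\cdots f_c)^{P-1}\notin\fm_o^{[P]}$ for $o\in O$.
\end{proof}

\begin{notation}
Let $\theta\in\Hom(\Lambda_x,\Z)\subset\Hom(\Lambda,\Q)$. Substitute
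\begin{equation}\label{subst}
u^\lambda=t^{\theta(\lambda)}v^\lambda,\qquad
x_j=t^{\lceil\theta(D_j)\rceil}\xi_j ,
\end{equation}
where $(v,\xi)$ are coordinates on a second copy of $U$. A homogeneous
function $s$ becomes $t^{\lceil\theta(\deg s)\rceil}s_\theta(t,v,\xi)$, with
$s_\theta$ regular on $\A^1\times U$.

Write $rB=\dv(g)$, and fix integers $m>\beta\ge0$. Let $V_m$ be the variety of
points $(v,\xi)\in U(\Fb[t]/t^m)$ such that
$$
f_{i,\theta}\equiv0\bmod t^m\ \ (1\le i\le c),\qquad
g_\theta\equiv0\bmod t^\beta,\qquad \phi_\theta\not\equiv0\bmod t .
$$
The constant terms of the $s_\theta$ with $\deg s=0$ define a morphism
$V_m\to X$. Denote its fiber over $y$ by $V_m(y)$. Let
$V_{m,b}(y)\subseteq V_m(y)$ be the locus where the ideal of $c\times c$
minors of the Jacobian matrix of $(f_{i,\theta})$ with respect to $(v,\xi)$
has order $b$.
\end{notation}

Let $k$ be a finite field of definition. An arc in $X(\cO)$ not contained in
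the singular locus lifts to $W(K)$. The lift has a {\em type} $\theta$, given
by $\theta(\lambda)=\ord u^\lambda$. A homogeneous $s\in R$ has order
$\theta(\deg s)+\ord H$ at the lift, where $H$ is the divisor of zeros of $s$
on $X$. Hence the lifts of type $\theta$ are, up to a set of measure zero, the
$\cO$-points $(v,\xi)$ of $U$ at which the $f_{i,\theta}$ vanish and
$\phi_\theta$ is a unit.

Let $\cA_b(y)$ be the set of arcs centered at $y$, with $\ord g\ge\beta$,
which have a lift of type $\theta$ and Jacobian order $b$.

\begin{lem}\label{jets}
There is a constant $\kappa$, depending only on $\theta$ and the equations,
such that for $m>2b+\beta$
$$
\limsup\ \log_q\mu_{X,0}(\cA_b(y))=\kappa-m(n+\rho)+\dim V_{m,b}(y).
$$
\end{lem}

\begin{proof}
The residue of $d\log u\wedge dx/f_1\cdots f_c$ generates the canonical module
of $W$. Its $r$-th power differs by a homogeneous unit from the product of a
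generator of $\cO_X(rK_X)$ with the $r$-th power of the invariant form on $T$.
This unit has constant order on the lifts of type $\theta$. The lifts of type
$\theta$ of a given arc form a torsor under $T(\cO)$, of volume
$(1-q^{-1})^\rho$. So $\mu_{X,0}(\cA_b(y))$ is
$q^\kappa(1-q^{-1})^{-\rho}$ times the volume of the set of lifts, computed
with the residue form of the equations $f_{i,\theta}$. By Hensel's lemma this
volume is $q^{-m(n+\rho)}\#V_{m,b}(y)(k)$. Now use the Lang--Weil estimates.
\end{proof}

\begin{lem}\label{usc}
The function $y\mapsto\dim V_m(y)$ is upper semi-continuous.
\end{lem}

\begin{proof}
Let $\G_m$ act on the coefficient of $t^a$ in $v^\lambda$ with weight $|G|a$,
and on the coefficient of $t^a$ in $\xi_j$ with weight
$|G|(a+\lceil\theta(D_j)\rceil-\theta(D_j))$. The coefficients of every
$s_\theta$ are homogeneous. So $\G_m\times T$ acts on $V_m$ over $X$. The
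weights are non-negative, so every point has a limit at $0\in\A^1$.

A fixed point of $\G_m$ is a constant jet $(v,\xi)$ with $\xi_j=0$ whenever
$\theta(D_j)\notin\Z$. At such a jet $f_{i,\theta}=f_i(v,\xi)$. Hence the
fixed locus is a closed $T$-stable subset of $W$.

The set $\Sigma$ of points where the fiber of $V_m\to X$ has local dimension
at least $\delta$ is closed and stable. So it has the same image in $X$ as
$\Sigma^{\G_m}\subseteq W$. This image is closed, since $W\to X$ is a good
quotient.
\end{proof}

\begin{lem}\label{thin}
There are constants $\epsilon>0$ and $C_1$, independent of $m$, with the
following property. If $\Sigma\subseteq V_m(x)$ is irreducible, and all the
Jacobian minors vanish modulo $t^b$ on $\Sigma$ for some $b\le m$, then
$$\dim\Sigma\le m(n+\rho)-\epsilon b+C_1.$$
\end{lem}

\begin{proof}
$Step\ 1:$ Consider the arcs $(\sigma,\gamma\circ\sigma)$ on $\A^1\times U$,
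where $\sigma$ has order $1$ and $\gamma$ reduces to a point of $\Sigma$. They
form an irreducible cylinder of codimension $1+m(e+\rho)-\dim\Sigma$. By
Theorem~\ref{dict}$.ii)$ it defines a divisorial valuation $\nu$ on
$\A^1\times U$. We have $\nu(t)=1$, and the log discrepancy of $\nu$ satisfies
$$A(\nu)\le 1+m(e+\rho)-\dim\Sigma.$$

$Step\ 2:$ Choose a $c\times c$ minor $\Delta$ of the Jacobian matrix of the
$f_i$ which is not zero on $W$. Let $P$ and $u^\lambda x^\alpha$ be given by
Lemma~\ref{fedder}, and put $h=\Delta(f_1\cdots f_c)^{P-1}$. We regard all
these as functions of $(t,v,\xi)$ through (\ref{subst}). Then
$$\nu(h)\ge(P-1)cm+b-C_2$$
for a constant $C_2$.

$Step\ 3:$ Let $\Psi$ be the operator on Laurent polynomials in $(t,v,\xi)$
which takes the $P$-th root of every term whose exponents are divisible by
$P$, and kills the other terms. It is the iterated Cartier operator, written
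in terms of the invariant top form of the torus. The Cartier operator
preserves forms with logarithmic poles along any prime divisor. Therefore
$$
P\,\nu(\Psi s)\ge\nu(s)-(P-1)\bigl(A(\nu)-\nu(t\xi_1\cdots\xi_e)\bigr).
$$
Take $s=h/u^\lambda x^\alpha$. Its monomials have degree zero, and their
exponents in the $x_j$ are greater than $-P$. So $\Psi s$ is the sum of a
nonzero constant and of monomials of degree zero which lie in the ideal
$(x_1,\ldots,x_e)$. These monomials are functions on $X$ vanishing at $x$, so
they have positive value. Hence $\nu(\Psi s)=0$. Since $\alpha_j\le P-1$, we
obtain $\nu(h)\le(P-1)A(\nu)+C_3$ for a constant $C_3$.

The three steps give the claim with $\epsilon=1/(P-1)$.
\end{proof}

\begin{proof} (of Proposition~\ref{precise})
Put $s=a(E;B)+d$ and $\beta=\ord_Eg$. After shrinking $C_E$, any given finite
collection of divisors has constant orders on it. So there are $\theta$ and
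$b_0$ such that all its arcs have lifts of type $\theta$ and Jacobian order
$b_0$. For general $y\in Z$, the arcs of $C_E$ centered at $y$ form a cylinder
of weight $s$. Note that $\mu_{X,B}=q^{\ord g/r}\mu_{X,0}$. So (\ref{LW}) and
Lemma~\ref{jets} give, for all large $m$,
$$
\dim V_m(y)\ge m(n+\rho)-\kappa-s-\beta/r .
$$
By Lemma~\ref{usc}, the same holds for $y=x$.

By Lemma~\ref{thin}, the Jacobian order $b$ at a general point of a component
of $V_m(x)$ of maximal dimension is bounded independently of $m$. So we can
choose $m>2b+\beta$. Lemma~\ref{jets} then gives
$\limsup\log_q\mu_{X,B}(x)\ge-s$. By Theorem~\ref{finite}$.iii)$,
$a(x;B)\le s$.
\end{proof}

\section{The mass of a point}

\begin{thm}\label{mass}
Fix $n$ and a finite field $k$. There is a finite extension $k_1$ of $k$ with
the following property. For every finite field $k'\supseteq k_1$ there is a
constant $\delta>0$ such that, over $k'$,
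$$\mu_{X,B}(x)\ge\delta\,|G|$$
for every $n$-dimensional strongly $F$-regular $N$-hyperquotient $(X,B)$,
whenever $(X,B)$, the point $x$ and the divisors in $\Lambda$ are defined over
$k$.
\end{thm}

\begin{proof}
$Step\ 1:$ {\em The finite cover.} Carry out Notation~\ref{pres} over $k$, and
let $S$ be the completion of $R/(u^\lambda-1;\lambda\in\Lambda_x)$ at the
point over $x$. It is a $G$-graded local ring, finite over
$S_0=\hat\cO_{X,x}$, and all its graded pieces are nonzero. It is a complete
intersection of dimension $n$. Setting $u=1$ causes no cancellation in a
homogeneous function. So $S$ is $F$-pure, by Lemma~\ref{fedder} and Fedder's
criterion \cite{Fe}.

Discard the redundant generators and equations, and keep the notation. Then
$$S=k[[x_1,\ldots,x_e]]/(f_1,\ldots,f_c),\qquad c=e-n,$$
where the $f_i\in\fm^2$ are $G$-homogeneous and
\begin{equation}\label{fp}
(f_1\cdots f_c)^{p-1}\notin\fm^{[p]} .
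\end{equation}
This forces $2c\le e$, that is $e\le 2n$. So we may fix $e$.

The tuples $(f_i)$ in $\fm^2$ which satisfy (\ref{fp}) form a compact set in
the $\fm$-adic topology, because $k$ is finite. It therefore suffices to find
$k_1$ and $\delta$ which work for all the tuples near a given tuple $(f_i^0)$,
whatever the group $G$ is.

$Step\ 2:$ {\em One arc.} A prime $\mathfrak p$ of height less than $c$ cannot
contain all the $f^0_i$, since then
$(f^0_1\cdots f^0_c)^{p-1}\in\mathfrak p^{[p]}$. So the $f_i^0$ define a
complete intersection of dimension $n$. It is $F$-pure, hence reduced.

On one of its components some Jacobian minor $\Delta$ is not zero, say the one
with respect to $x_{n+1},\ldots,x_e$. Then none of $x_1,\ldots,x_n$ vanishes
on this component. Choose a formal curve on it along which
$\Delta x_1\cdots x_n\ne0$, and normalize. We get a finite field $k_1$ and
$\gamma\in(tk_1[[t]])^e$ with
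$$
f_i^0(\gamma)=0,\qquad b:=\ord(\Delta x_1\cdots x_n)(\gamma)<\infty .
$$
Fix $l>2(b+c)+ep$, and assume from now on that $f_i\equiv f_i^0\bmod\fm^l$.
By (\ref{fp}), each $f_i$ contains a monomial $x^{\alpha_i}$ of degree less
than $l$. Let $k'\supseteq k_1$ have $q$ elements, and put $\cO=k'[[t]]$,
$K=k'((t))$.

$Step\ 3:$ {\em Small group elements.} Let $M$ be the kernel of the surjective
degree map $\Z^e\to G$. Its dual lattice $M^*\supseteq\Z^e$ has
$|M^*/\Z^e|=|G|$. By the pigeonhole principle, at least $|G|/(4l)^e$ vectors
$h\in M^*$ satisfy $|h_j|<1/4l$ for all $j$.

Let $H_j$ be the divisor of zeros of $x_j$ on $X$. For such an $h$, let
$\cA_h$ be the set of arcs centered at $x$ with $\ord H_j\in h_j+\Z$ for all
$j$. These sets are disjoint. So it remains to prove that
\begin{equation}\label{sector}
\mu_{X,B}(\cA_h)\ge q^{-nl-b-1}.
\end{equation}

$Step\ 4:$ {\em Twisting the arc.} Let $\chi:M\to1+t^l\cO$ be a homomorphism.
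Choose $\tau\in(\overline K{}^*)^e$ with
$\tau^m=t^{\langle h,m\rangle}\chi(m)$ for $m\in M$. Then $\ord\tau_j=h_j$.
Put
$$F_i(y)=\tau^{-\alpha_i}f_i(\tau_1ty_1,\ldots,\tau_ety_e).$$
A monomial $x^\alpha$ of $f_i$ contributes
$\tau^{\alpha-\alpha_i}t^{|\alpha|}y^\alpha$. Here $\alpha-\alpha_i\in M$, so
the coefficient lies in $K$.
\begin{itemize}
\item If $|\alpha|<l$, the integer $\langle h,\alpha-\alpha_i\rangle$ has
absolute value less than $1$. So it is zero, and
$\tau^{\alpha-\alpha_i}\equiv1\bmod t^l$.
\item If $|\alpha|\ge l$, the order of the coefficient is an integer which is
at least $|\alpha|(1-1/2l)$. So it is at least $l$, and it tends to infinity
with $|\alpha|$.
\end{itemize}
Thus $F_i$ converges on $\cO^e$, and $F_i(y)\equiv f_i^0(ty)\bmod t^l$. At
$\gamma/t$, its minor with respect to $y_{n+1},\ldots,y_e$ has order at most
$b+c$. By Hensel's lemma, the $F_i$ have a common zero $y\in\cO^e$ with
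$y_j=\gamma_j/t$ for $j\le n$.

The homomorphism $S\to\overline K$ given by $x_j\mapsto\tau_jty_j$ maps $S_0$
into $\cO$. It defines an arc on $X$ centered at $x$. This arc belongs to
$\cA_h$, unless it is contained in some $H_j$ with $j>n$. It satisfies
\begin{equation}\label{orders}
\ord(H_1+\cdots+H_n)\le b+1 .
\end{equation}

$Step\ 5:$ {\em The volume.} Let $m_1,\ldots,m_n$ be a basis of
$M\cap(\Z^n\times0)$, which is a direct summand of $M$. The monomials
$x^{m_i}$ are rational functions on $X$. They define a map
$\psi:X\dashrightarrow\G_m^n$, regular near $x$ away from
$H_1\cup\cdots\cup H_n$. On the arc of Step 4, $x^{m_i}$ takes the value
$t^{\langle h,m_i\rangle}\gamma^{m_i}\chi(m_i)$. As $\chi$ varies, these
points fill a coset of $(1+t^l\cO)^n$, of Haar measure $q^{-nl}$.

The arcs contained in a proper closed subset of $X$ have an image of measure
zero. Let $\cA'_h\subseteq\cA_h$ be the subset where (\ref{orders}) holds, and
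let $\eta=d\log x^{m_1}\wedge\cdots\wedge d\log x^{m_n}$. The change of
variables inequality gives
$$\int_{\cA'_h}|\eta|\ge q^{-nl}.$$
The form $\eta$ has at most simple poles, so
$\dv(\eta)+B+H_1+\cdots+H_n\ge0$ near $x$. Hence
$|\eta|\le q^{b+1}\mu_{X,B}$ on $\cA'_h$. This proves (\ref{sector}).
\end{proof}

\section{Termination}

Let $(X_i,B_i)$ be as in part (2) of the Main Theorem. Let $L_i\subset X_i$
and $L_i^+\subset X_{i+1}$ be the loci attached in Section 1 to the $i$-th
flip. We write $a_i(\cdot)$ for $a(\cdot\,;B_i)$ and $\mu_i$ for
$\mu_{X_i,B_i}$. We identify the Weil divisors on all the $X_i$.

\begin{lem}\label{descent}
There are a finite field $k$ and a finitely generated group $\Lambda_0$ of
Weil divisors defined over $k$, with the following properties. All the pairs
$(X_i,B_i)$ and the birational maps between them are defined over $k$, and
$\Lambda_0$ maps onto every local class group of every $X_i$.
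\end{lem}

\begin{proof}
The classes algebraically equivalent to zero form a divisible subgroup
$\Cl^0$ of $\Cl(X_0)$, with finitely generated quotient \cite{LN}. Choose
$\Lambda_0$ mapping onto this quotient, and a field of definition $k$ for
$\Lambda_0$ and $(X_0,B_0)$.

The torsion subgroup of the class group of a strongly $F$-regular local ring
is finite \cite{Po}. So the local class groups of the $\Q$-factorial variety
$X_i$ are finite, and $\Cl^0$ maps to zero in them. Thus $\Cl^0$ is a
divisible group of Cartier classes on $X_i$, and so it is numerically trivial.
It follows that $\Lambda_0$ maps onto the local class groups, and that it
contains an ample divisor of $X_i$. The section ring of this divisor is
defined over $k$, hence so is $X_i$.
\end{proof}

\begin{prop}\label{local}
For every finite field $k'\supseteq k$, only finitely many $L_i$ contain a
$k'$-point. In particular, for every prime divisor $E$ over $X_0$, the
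sequence $a_i(E)$ is eventually constant.
\end{prop}

\begin{proof}
The $X_i$ are proper and birational. So over any finite field their sets of
arcs agree up to measure zero, and $\mu_0\ge\mu_1\ge\cdots$. By
Lemma~\ref{descent}, the group $\Lambda$ of Definition~\ref{hq} may be
replaced by a subgroup of $\Lambda_0$ with the same group $G$.

$Step\ 1:$ Apply Theorem~\ref{mass} to $k'$. We get a finite field
$k''\supseteq k'$ and $\delta>0$ such that, over $k''$,
$$\mu_i(x)\ge\delta|G|\quad\text{for all }i\text{ and all }x\in X_i(k').$$
By Theorem~\ref{finite}$.iii)$ we can take $k''$ so large that $\mu_0$ has
finite mass. Then $|G|$ is bounded, and $|G|N(K_{X_i}+B_i)$ is Cartier at $x$.

The same argument applies with $k''$ in place of $k'$. So there is $r>0$ such
that $r(K_{X_i}+B_i)$ is Cartier at every $k''$-point of every $X_i$.

$Step\ 2:$ Let $k''$ have $q$ elements, and let $x\in L_i(k')$. On the arcs
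over $k''$ we have $\mu_{i+1}=q^{-\ord D}\mu_i$, where $D$ is the difference
of the two log canonical divisors on a common model. For an arc centered at
$x$, the number $\ord D$ is positive. It lies in $\frac1r\Z$, because both
centers of the arc are $k''$-points. So the $i$-th flip decreases the total
mass by at least $\delta(1-q^{-1/r})$. This can happen only finitely often.

$Step\ 3:$ Given $E$, choose $k'$ over which $E$ is defined and has a
nonsingular rational point. By the Lang--Nishimura lemma, the center of $E$ on
each $X_i$ has a $k'$-point. So it lies in $L_i$ for only finitely many $i$.
\end{proof}

\begin{proof} (of part (2) of the Main Theorem)
Assume that the sequence is infinite. Put
$$\alpha_i=a_i(L_i),\qquad\alpha=\liminf\alpha_i .$$
By part (1), $0<\alpha_i\le n$.

$Step\ 1:$ {\em We have $\alpha_i\ge\alpha$ for large $i$.} Choose $i_0$ with
$\alpha_i>\alpha-1$ for $i\ge i_0$. Choose $\beta<\alpha$ such that no log
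discrepancy of $(X_{i_0},B_{i_0})$ lies in $(\beta,\alpha)$. Then choose
$i_1\ge i_0$ with $\alpha_i>\beta$ for $i\ge i_1$.

Suppose that $i\ge i_1$, that $E$ has center in $L_i$, and that
$a_i(E)<\alpha$. Let $j\ge i_0$ be the first index for which $E$ has center in
$L_j$. Then
$$\alpha_j\le a_j(E)=a_{i_0}(E)<\alpha .$$
So $a_j(E)\le\beta$, and $j<i_1$. Also $a_j(E)<\alpha_j+1$. By
Theorem~\ref{finite}$.ii)$ there are only finitely many such $E$. By
Proposition~\ref{local}, each of them occurs for only finitely many $i$.

After dropping finitely many flips, we may assume $\alpha_i\ge\alpha$ for all
$i$.

$Step\ 2:$ {\em We have $\alpha_i=\alpha$ for infinitely many $i$.} Otherwise
we may assume that $\alpha_i>\alpha$ for all $i$. Let $E$ have center in some
$L_i$. Looking at the first such $i$, we find $a_0(E)>\alpha$. So every
$\alpha_i$ is at least the smallest log discrepancy of $(X_0,B_0)$ which
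exceeds $\alpha$. This contradicts the definition of $\alpha$.

Hence there is $d$ such that, for infinitely many $i$, some divisor $E$ with
$a_i(E)=\alpha$ has a $d$-dimensional center contained in $L_i$.

$Step\ 3:$ We conclude as in \cite{Sh04}. By part (1), the sets
$$Y_i=\{x\in X_i;\ a_i(x)\le\alpha+d\}$$
are closed. The flip identifies $Y_i\setminus L_i$ with
$Y_{i+1}\setminus L_i^+$; call this set $Y_i^\circ$.

We claim that $Y_{i+1}\cap L_i^+$ contains no subvariety $Z$ of dimension $d$.
Otherwise, Theorem~\ref{finite}$.i)$ gives a divisor $E$ with center $Z$ and
$a_{i+1}(E)\le\alpha$. Then $\alpha_i\le a_i(E)<\alpha$, contrary to Step 1.
On the other hand, by Step 2 and Proposition~\ref{precise}, $Y_i\cap L_i$
contains a subvariety of dimension $d$ for infinitely many $i$.

Let $H(Y)$ be the span of the classes of $d$-dimensional subvarieties in the
$\ell$-adic Borel--Moore homology $H_{2d}(Y)$, where $\ell\ne p$. It is finite
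dimensional. By the claim, the restriction $H(Y_{i+1})\to H(Y_i^\circ)$ is an
isomorphism. The restriction $H(Y_i)\to H(Y_i^\circ)$ is surjective. It kills
the class of any $d$-dimensional subvariety of $Y_i\cap L_i$, and such a class
is not zero because $Y_i$ is projective. So $\dim H(Y_i)$ never increases, and
it drops infinitely often. This is impossible.
\end{proof}

\begin{thebibliography}{EM09}

\bibitem[Am]{Am} F. Ambro, {\em On minimal log discrepancies}, Math. Res.
Lett. 6 (1999), 573--580.

\bibitem[Ba]{Ba} V. Batyrev, {\em Birational Calabi--Yau $n$-folds have equal
Betti numbers}, in: New trends in algebraic geometry, Cambridge, 1999.

\bibitem[Bo]{Bo} A. Borisov, {\em Minimal discrepancies of toric
singularities}, Manuscripta Math. 92 (1997).

\bibitem[CY]{CY} J. Carvajal-Rojas, T. Yasuda, {\em On the behavior of stringy
motives under Galois quasi-\'etale covers}, preprint (2021).

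\bibitem[DL]{DL} J. Denef, F. Loeser, {\em Germs of arcs on singular algebraic
varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem[dFEI]{dFEI} T. de Fernex, L. Ein, S. Ishii, {\em Divisorial
valuations via arcs}, Publ. RIMS 44 (2008).

\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, {\em Contact loci
in arc spaces}, Compos. Math. 140 (2004).

\bibitem[EM04]{EM04} L. Ein, M. Musta\c t\u a, {\em Inversion of adjunction
for local complete intersection varieties}, Amer. J. Math. 126 (2004).

\bibitem[EM09]{EM09} L. Ein, M. Musta\c t\u a, {\em Jet schemes and
singularities}, Proc. Sympos. Pure Math. 80.2 (2009).

\bibitem[EMY]{EMY} L. Ein, M. Musta\c t\u a, T. Yasuda, {\em Jet schemes, log
discrepancies and inversion of adjunction}, Invent. Math. 153 (2003).

\bibitem[Fe]{Fe} R. Fedder, {\em $F$-purity and rational singularity}, Trans.
Amer. Math. Soc. 278 (1983).

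\bibitem[GNS]{GNS} Y. Gongyo, Y. Nakamura, K. Shibata, {\em Lower
semi-continuity of minimal log discrepancies implies precise inversion of
adjunction for dlt pairs}, arXiv:2612.20564.

\bibitem[HW]{HW} N. Hara, K.-i. Watanabe, {\em $F$-regular and $F$-pure rings
vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11
(2002).

\bibitem[Ha]{Ha} K. Hashizume, {\em Full termination of MMP for klt pairs with
big boundaries}, arXiv:2609.33679.

\bibitem[IR]{IR} S. Ishii, A. Reguera, {\em Singularities in arbitrary
characteristic via jet schemes}, in: Hodge theory and $L^2$-analysis, Int.
Press, 2017.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic
varieties}, Cambridge, 1998.

\bibitem[La]{La} A. Landi, {\em Minimal log discrepancies are lower
semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LN]{LN} S. Lang, A. N\'eron, {\em Rational points of abelian
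varieties over function fields}, Amer. J. Math. 81 (1959).

\bibitem[Na]{Na} Y. Nakamura, {\em On semi-continuity problems for minimal log
discrepancies}, J. Reine Angew. Math. 711 (2016).

\bibitem[NS22]{NS22} Y. Nakamura, K. Shibata, {\em Inversion of adjunction for
quotient singularities}, Algebr. Geom. 9 (2022).

\bibitem[NS26]{NS26} Y. Nakamura, K. Shibata, {\em A characterization of
virtually free actions via arc spaces and its application to the lower
semi-continuity conjecture}, arXiv:2606.24592.

\bibitem[OA]{OA} OpenAI, {\em Termination of generalized log canonical flips
on compact K\"ahler fourfolds}, preprint (2026), github.com/openai/math.

\bibitem[Po]{Po} T. Polstra, {\em A theorem about maximal Cohen--Macaulay
modules}, Int. Math. Res. Not. (2022).

\bibitem[Sh88]{Sh88} V. V. Shokurov, {\em Problems about Fano varieties}, in:
Birational geometry of algebraic varieties, open problems, Katata, 1988.

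\bibitem[Sh04]{Sh04} V. V. Shokurov, {\em Letters of a bi-rationalist V.
Minimal log discrepancies and termination of log flips}, Proc. Steklov Inst.
Math. 246 (2004).

\bibitem[Ta]{Ta} N. Takahashi, {\em Descending chain condition for stringy
invariants}, RIMS K\^oky\^uroku Bessatsu B24 (2011).

\bibitem[TC]{Six} {\em Termination in codimension three for flips of terminal
varieties with difficulty zero}, arXiv:2612.32228.

\bibitem[Wa]{Wa} C.-L. Wang, {\em On the topology of birational minimal
models}, J. Differential Geom. 50 (1998).

\bibitem[Ya]{Ya} T. Yasuda, {\em The wild McKay correspondence and $p$-adic
measures}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Zhu]{Zhu} Z. Zhu, {\em Log canonical thresholds in positive
characteristic}, Math. Z. 287 (2017).

\end{thebibliography}

\end{document}
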